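# Convexity testing with polynomially many queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fitting of a convex function to the values and slopes of an arbitrary smooth function is posed as a convex program, whose dual is a transport problem with a Rényi entropy constraint of infinite order. The dual shows that, under a log-concave density, a smooth function with little negative curvature on average is close to a convex function, with a loss only polynomial in the dimension. Consequently, convexity of a subset of $\mathbb R^d$ can be tested to accuracy $\varepsilon$, under any log-concave distribution and with one-sided error, by a number of membership queries polynomial in $d/\varepsilon$. For the Gaussian distribution, the best earlier bound known to us is exponential in $\sqrt d$.

## 1. Introduction.

Our aim is to show that the convexity of a high-dimensional set can be tested by inspecting polynomially many of its points. The set is arbitrary, and is accessible only by asking whether chosen points belong to it. A test must accept convex sets and reject those that differ from every convex set by probability at least $\varepsilon$, under a reference distribution. The standard Gaussian is the leading case, but one procedure will serve for all log-concave distributions.

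The study of such tests in high dimensions goes back to Rademacher and Vempala (2004). They, and later Blais and Bommireddi (2020), showed that the natural tests based on random segments and random convex hulls can require exponential effort. Estimating the set first is also expensive; see Klivans, O'Donnell and Servedio (2008) and Kur, Dagan and Rakhlin (2019). For the Gaussian distribution and fixed $\varepsilon$, Chen, Freilich, Servedio and Sun (2017) obtained a test using $2^{O(\sqrt d\log d)}$ observations. Tests that never reject a convex set have needed at least exponentially many in $d$; see also Harms and Yoshida (2022). Chen, De, Nadimpalli, Servedio and Waingarten (2025) proved that tests of the latter kind need $d^{\Omega(1)}$ queries, and that nonadaptive tests need almost $d^{1/4}$. This left open whether the true cost is polynomial.

Our approach to the question has a formal resemblance to an idea of Koenker and Mizera (2010). They impose a shape constraint by optimizing over the cone of convex functions, and pass to a dual in which mass is rearranged subject to an entropy criterion. The fidelity criterion is chosen so that this entropy, a member of the Rényi family, suits the form of concavity at hand. In Section 3 our dual is a partial transport problem, whose density bounds correspond to the infinite-order end of the family. This dual carries mass along segments on which convexity fails, and the mass in transit never exceeds the reference density. A global failure of convexity therefore produces negative curvature at typical points, where the tests of Section 4 can find it. Proofs are collected in Appendix A.

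## 2. Convex sets and their testing.

Throughout, $B$ is the closed Euclidean unit ball, and the sets and functions being tested are Borel.

### 2.1. Reference densities.

For $\rho<0$, a density $f$ is *$\rho$-concave* if $f^\rho$ is convex, with the convention $0^\rho=+\infty$. Log-concavity is the limiting case $\rho=0$, and the classes grow as $\rho$ decreases; see Borell (1975). Our structural results need only the following condition.

(A1) $\mu$ is a finite measure on $\mathbb R^d$ with a $-1/d$-concave density $f$.

The condition admits all log-concave densities and the multivariate Student densities. It survives restriction to a convex set.

### 2.2. Testing with membership queries.

Given a probability measure $\mu$, a set $A$ is *$\varepsilon$-far from convex* if $\mu(A\triangle K)\ge\varepsilon$ for every convex set $K$. A test may draw points from $\mu$, and may query whether $x\in A$ for any $x$. It is *nonadaptive* if all queries are chosen before any answer is seen.

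**Theorem 2.1.** *There is an absolute constant $c$ such that, for every $d\ge1$ and $0<\varepsilon<1$, some randomized test uses at most $(2d/\varepsilon)^c$ draws and queries and has the following property. For every probability measure $\mu$ with a log-concave density, it accepts every convex set with probability one, and rejects every set that is $\varepsilon$-far from convex with probability at least $2/3$.*

The test knows nothing of $\mu$ beyond its draws. If errors of both kinds are allowed, adaptivity can be dispensed with in the Gaussian case.

**Theorem 2.2.** *For standard Gaussian $\mu$, there is a nonadaptive test with at most $(2d/\varepsilon)^c$ queries, $c$ an absolute constant, that accepts every convex set and rejects every set $\varepsilon$-far from convex, each with probability at least $2/3$.*

Together with the lower bounds of Chen et al. (2025), these theorems show that the Gaussian query complexity is $d^{\Theta(1)}$ in both settings, for sufficiently small fixed $\varepsilon$.

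### 2.3. Local and global convexity.

For $\varphi\in C^2(\mathbb R^d)$, we measure the local failure of convexity by
$$
\lambda(x)=\max\{0,-\lambda_{\min}(\nabla^2\varphi(x))\}.
$$
To leave some room for error, fix $\kappa>0$ and put
$$
v(x)=\varphi(x)+\frac\kappa2|x|^2,\qquad \ell_x(y)=v(x)+\nabla v(x)^\top(y-x).
$$
Call a compact set $S$ *supporting* if $\ell_x(y)\le v(y)$ for all $x,y\in S$. On a nonempty supporting set, $v$ coincides with the convex function
$$
g_S=\max_{x\in S}\ell_x. \tag{2.1}
$$
This is a version, with slopes included, of the discrete convexity used by Koenker and Mizera.

We seek a large supporting set when $\int\lambda\,d\mu$ is small. If $\ell_x(y)>v(y)$, there is negative curvature somewhere between $x$ and $y$. In high dimensions, however, a segment between typical points usually runs through a region of exponentially small probability. The offending points must therefore be paired with care, and duality supplies the pairing.

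## 3. Duality, entropy and transport.

For $\alpha>1$, the Rényi family of Koenker and Mizera pairs the fidelity $\psi(t)=(-t)_+^\beta/\beta$ with the entropy integrand $\psi^*(-s)=s^\alpha/\alpha$, $s\ge0$, where $1/\alpha+1/\beta=1$. The pair we use coincides with the limit as $\alpha\to\infty$:
$$
\psi(t)=(-t)_+,\qquad
\psi^*(-s)=\begin{cases}0,&0\le s\le1,\\+\infty,&\text{otherwise.}\end{cases}
$$
Finite entropy now means a density at most one with respect to $\mu$.

### 3.1. The primal formulation.

Let $C$ be a closed box, $S\subset C$ a nonempty compact set, and $\mathcal K$ the cone of finite convex functions on $\mathbb R^d$. We would like $g\in\mathcal K$ to lie above the tangents at $S$ and below $v$, throughout $C$. The two residuals are the continuous functions
$$
a(x)=\psi\Bigl(\min_{y\in C}\{g(y)-\ell_x(y)\}\Bigr),\quad x\in S,
\qquad
b(y)=\psi\bigl(v(y)-g(y)\bigr),\quad y\in C.
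$$
Whatever the choice of $g$,
$$
\ell_x(y)-v(y)\le a(x)+b(y)\qquad\text{on }S\times C. \tag{3.1}
$$
The primal problem is the convex program
$$
\int_S a\,d\mu+\int_C b\,d\mu=\min_g!\qquad\text{subject to }g\in\mathcal K. \tag{3.2}
$$

### 3.2. The dual formulation.

The dual variable is a nonnegative measure $\pi$ on $S\times C$, with marginals $\pi_0$ and $\pi_1$. The two entropy terms reduce to bounds on these marginals:
$$
\int\{\ell_x(y)-v(y)\}\,d\pi=\max_\pi!\qquad\text{subject to }\pi_0\le\mu,\quad \pi_1\le\mu. \tag{3.3}
$$

**Theorem 3.1.** *Problems (3.2) and (3.3) have equal values. They admit solutions $g$ and $\pi$ such that*

(i) *for $\pi$-almost every $(x,y)$, equality holds in (3.1) and $\nabla v(x)\in\partial g(y)$;*

(ii) *$\pi_0=\mu$ on $\{a>0\}$, and $\pi_1=\mu$ on $\{b>0\}$.*

Part (ii) corresponds to the relation $f=-\psi'(g)$ between the dual and primal solutions in Koenker and Mizera (2010). Problem (3.3) is a partial transport problem of the type studied by Caffarelli and McCann (2010), whose device of an added point we use in the proof.

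### 3.3. The interpretation of the dual.

In density estimation, the dual constraint says that the fitted distribution precedes the data in the convex order; see Dümbgen, Samworth and Schuhmacher (2011) and Barber and Samworth (2021). Here the slopes are also data, and the rearrangement instead joins points of equal slope. Let $\pi_t$ be the image of $\pi$ under $(x,y)\mapsto(1-t)x+ty$. For a supporting set, the entropy constraint at the two ends holds all along the way.

**Theorem 3.2.** *Suppose that (A1) holds, that $S$ is supporting, and that $\nabla^2v$ is positive definite on $S$. Then the solution in Theorem 3.1 satisfies $\pi_t\le\mu$ for all $0\le t\le1$.*

The underlying principle is the displacement convexity of McCann (1997), along the generalized geodesics of Ambrosio, Gigli and Savaré (2008). It allows us to charge every nonzero residual to curvature at typical points.

**Corollary 3.1.** *Under the assumptions of Theorem 3.2,*
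$$
\mu\{x\in S:a(x)>0\}+\mu\{y\in C:b(y)>0\}\le\frac2\kappa\int_C\lambda\,d\mu .
$$

### 3.4. From curvature to convexity.

The corollary presupposes a supporting set, which is what we set out to find. But such sets exist in very small boxes, and the corollary merges those of two neighboring boxes. The mass lost in a merger is controlled by the curvature of the original function, regardless of earlier losses. The losses therefore add rather than multiply.

**Theorem 3.3.** *Suppose that $\mu$ satisfies (A1) and is carried by a compact convex set $K\subset B$. Let $\nabla^2\varphi$ be $L$-Lipschitz in operator norm, let $0<\kappa\le L$, and put $m=\lceil\log_2(4L\sqrt d/\kappa)\rceil$. Then there is a supporting set $S\subset K$ with*
$$
\mu(K\setminus S)\le\frac{2+4dm}{\kappa}\int\lambda\,d\mu .
$$

Two precedents come from testing monotonicity. Fischer et al. (2002) relate the mass that must be deleted to matchings of violating pairs. Ferreira Pinto (2024) uses optimal transport to bound the distance from monotonicity by the negative part of the gradient.

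## 4. Construction and power of the tests.

We first test functions, and then reduce sets to functions.

### 4.1. Functions.

Fix a compact convex set $K\subset B$, a function $F:\mathbb R^d\to[0,1]$, and an integer $M\ge\max(d,M_0)$, where $M_0$ is a sufficiently large absolute constant. Put
$$
\eta=M^{-4},\qquad h=M^{-28},\qquad n=M^{136},
$$
and let $k$ be the probability density proportional to $\prod_{i\le d}(1-z_i^2)_+^4$.

A round of the test draws $X$ from $\mu$, and ends at once if $X\notin K$. Otherwise it draws independent $Z_0,\dots,Z_n$ from $k$ and forms
$$
W=X+\eta Z_0,\qquad
\hat H=\frac1{n\eta^2}\sum_{i=1}^nF(X+\eta Z_i)\frac{\nabla^2k(Z_i)}{k(Z_i)}.
$$
Let $\theta$ be a unit eigenvector for the least eigenvalue of $\hat H$. The round rejects if either of the following holds:

(T1) $|F(W)-F(X)|>M^{-2}$;

(T2) $F(W+h\theta)+F(W-h\theta)-2F(W)<-M^{-69}$.

The test runs $M^{92}$ independent rounds, and accepts if none rejects. Its *nonadaptive form* replaces (T2) by the condition $\lambda_{\min}(\hat H)<-M^{-12}/2$.

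**Theorem 4.1.** *Let $\mu$ be a probability measure satisfying (A1).*

(i) *Suppose that, on $K+M^{-1}B$, the function $F$ is uniformly within $M^{-70}$ of a convex $M$-Lipschitz function. Then the test always accepts, and its nonadaptive form accepts with probability at least $1-1/M$.*

(ii) *If $\int_K|F-g|\,d\mu>1/M$ for every $g\in\mathcal K$, then each form accepts with probability at most $1/M$.*

Berman, Raskhodnikova and Yaroslavtsev (2014) introduced the testing of convex functions in the $L_1$ distance, with a bound exponential in the dimension. Theorem 4.1 gives a polynomial bound without any smoothness assumption.

**Corollary 4.1.** *There is a test that evaluates $F:[0,1]^d\to[0,1]$ at $(2d/\varepsilon)^{O(1)}$ points and always accepts if $F$ is convex. It rejects with probability at least $2/3$ if $F$ has $L_1$ distance at least $\varepsilon$ from every real-valued convex function.*

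### 4.2. Sets.

With $c_0$ a sufficiently large absolute constant, put
$$
T=\lceil c_0d/\varepsilon\rceil,\qquad M=T^8,\qquad r_0=T^{-3},\qquad\tau=T^{-4},
$$
and let $j$ be the least integer with $2^{-j}\le r_0M^{-70}$. Suppose that affine coordinates have been chosen.

We compute what would be the gauge of $A\cap B$ if $A$ were convex. Bisection is the usual tool for this; see, for example, Lee, Sidford and Vempala (2018). For a unit vector $u$, start with the interval $[r_0,1]$. Keep its upper half if its midpoint $s$ satisfies $su\in A$, and its lower half otherwise. Let $r(u)$ be the lower endpoint after $j$ such steps, and define
$$
G(x)=\frac{|x|}{r(x/|x|)},\qquad G(0)=0,\qquad F=\min\{1,r_0G/2\}.
$$
For every $A$, the function $G$ is Borel and positively homogeneous, and $F=r_0G/2$ on $2B$. The *radial test* has two steps.

(S1) Draw $T^2$ points from $\mu$, and reject if any of them lies in
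$$
D=\{x\in B\setminus A:G(x)<1\}\cup\{x\in B\cap A:G(x)>1+\tau\}.
$$

(S2) Apply the test of Section 4.1 to $F$, with $K=B$.

The nonadaptive form of the radial test uses the nonadaptive form of (S2). On each ray, it queries in advance every point that bisection might visit.

**Proposition 4.1.** *Let $\mu$ be a probability measure with a log-concave density $f$.*

(i) *If $A$ is convex and contains $r_0B$, then the radial test always accepts, and its nonadaptive form accepts with probability at least $1-1/M$.*

(ii) *If $A$ is $\varepsilon$-far from convex, and*
$$
\mu(A\setminus B)\le\varepsilon/8,\qquad f(0)\ge e^{-T^3}\sup f, \tag{4.1}
$$
*then each form accepts with probability at most $1/M$.*

Theorems 2.1 and 2.2 follow by choosing the coordinates from a preliminary sample.

## 5. Extensions and conclusions.

We have shown that convexity can be tested at polynomial cost under every log-concave distribution. The exponent obtained is very large. We have not tried to reduce it, and its optimal value remains open.

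Two neighboring problems lie outside our results. In tolerant testing, sets moderately close to convex must also be accepted; for this, Chen et al. (2025) prove that nonadaptive tests need $2^{\Omega(d^{1/4})}$ queries. In the original model of Rademacher and Vempala (2004), distance is relative to the volume of the unknown set. The reference measure is then not known to satisfy (A1), so Theorem 3.2 does not apply. It would be interesting to find a substitute for it in that setting.

## Appendix A: Proofs

We use four published results.

(F1) *Kantorovich duality* [Santambrogio (2015), Chapter 1]. Take finite measures of equal mass on two compact metric spaces, and a continuous gain function $w$ on their product. The maximum of the integral of $w$ over couplings is attained. It equals the minimum of the sum of the integrals of $\tilde a$ and $\tilde b$ over continuous functions with $\tilde a(x)+\tilde b(y)\ge w(x,y)$, and this minimum is also attained.

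(F2) *Monotone change of variables* [McCann (1997), Section 4]. Let $u$ be finite and convex on an open convex set $\Omega$, and let $\nabla^2u$ be its almost everywhere defined Alexandrov Hessian. For Borel $\chi\ge0$,
$$
\int_\Omega\chi(\nabla u)\det\nabla^2u\,dp\le\int\chi\,dx.
$$
If $\nabla u$ carries a finite measure $q\,dp$ on $\Omega$ to a measure with density $\tilde q$, then $q=\tilde q(\nabla u)\det\nabla^2u$ almost everywhere with respect to $q\,dp$.

(F3) If $X$ has a log-concave density $f$ on $\mathbb R^d$, then $E\log(\sup f/f(X))\le d$ [Bobkov and Madiman (2011)].

(F4) Every convex set in $\mathbb R^d$ has standard Gaussian surface area at most $4d^{1/4}$ [Ball (1993)].

**Proof of Theorem 3.1.** For any $g\in\mathcal K$ and any feasible $\pi$, inequality (3.1) gives
$$
\int\{\ell_x(y)-v(y)\}\,d\pi\le\int a\,d\pi_0+\int b\,d\pi_1\le\int_Sa\,d\mu+\int_Cb\,d\mu. \tag{A.1}
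$$

Adjoin an isolated point $*$ to each of $S$ and $C$, and equip the enlarged spaces with the measures
$$
\mu|_S+(1+\mu(C))\delta_*,\qquad \mu|_C+(1+\mu(S))\delta_*.
$$
Let the gain be $\ell_x(y)-v(y)$ on $S\times C$, and zero elsewhere. Take an optimal coupling and optimal functions $\tilde a,\tilde b$ from (F1). Then $\tilde a(x)+\tilde b(y)$ equals the gain almost everywhere under this coupling.

Every coupling gives mass at least one to $(*,*)$, so $\tilde a(*)+\tilde b(*)=0$. After adding and subtracting a constant, both terms vanish. The constraints involving $*$ then give $\tilde a,\tilde b\ge0$. The restriction $\pi$ of the coupling to $S\times C$ is feasible for (3.3), with value $\int_S\tilde a\,d\mu+\int_C\tilde b\,d\mu$.

Define, on all of $\mathbb R^d$,
$$
g=\max_{x\in S}\{\ell_x-\tilde a(x)\}.
$$
This function is convex and satisfies $g\le v+\tilde b$ on $C$. Hence its residuals obey $a\le\tilde a$ and $b\le\tilde b$, and equality holds throughout (A.1). This proves the optimality of $g$ and $\pi$, the almost everywhere equality in (3.1), and part (ii).

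Finally, for $\pi$-almost every $(x,y)$,
$$
\ell_x(y)-\tilde a(x)=v(y)+\tilde b(y)\ge g(y).
$$
The affine minorant $\ell_x-\tilde a(x)$ therefore touches $g$ at $y$, so $\nabla v(x)\in\partial g(y)$. $\square$

**Proof of Theorem 3.2.** We may assume $\pi\ne0$. Let $\nu$ be the image of $\pi$ under $(x,y)\mapsto p=\nabla v(x)$. The map $\nabla v$ is a local diffeomorphism at each point of $S$, and $\pi_0$ is absolutely continuous. Thus $\nu$ has a density $q$.

Because $S$ is supporting, $p\in\partial g_S(x)$, with $g_S$ as in (2.1). By Theorem 3.1, also $p\in\partial g(y)$ for $\pi$-almost every pair. In terms of convex conjugates,
$$
x\in\partial g_S^*(p),\qquad y\in\partial g^*(p).
$$
Boundaries of convex sets are Lebesgue null. So $\nu$ is carried by the intersection $\Omega$ of the interiors of the domains of the two conjugates, and both are twice differentiable $\nu$-almost everywhere. Consequently, $\pi$ is the image of $\nu$ under $(\nabla g_S^*,\nabla g^*)$.

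Put $u_t=(1-t)g_S^*+tg^*$ and $J_t=\det\nabla^2u_t$. Then $\nabla u_t$ carries $\nu$ to $\pi_t$. Since $\pi_0,\pi_1\le\mu$, the second part of (F2) gives
$$
q\le f(\nabla u_0)J_0,\qquad q\le f(\nabla u_1)J_1,\qquad\nu\text{-almost everywhere}.
$$
By (A1) and the concavity of $\det^{1/d}$ on positive semidefinite matrices,
$$
\begin{aligned}
f(\nabla u_t)^{-1/d}
&\le(1-t)f(\nabla u_0)^{-1/d}+tf(\nabla u_1)^{-1/d}\\
&\le q^{-1/d}\{(1-t)J_0^{1/d}+tJ_1^{1/d}\}\le(J_t/q)^{1/d}.
\end{aligned}
$$
Hence $q\le f(\nabla u_t)J_t$ almost everywhere. For any Borel set $E$, the first part of (F2) now yields
$$
\pi_t(E)=\int_\Omega1_E(\nabla u_t)\,q\,dp\le\int_\Omega(1_Ef)(\nabla u_t)\,J_t\,dp\le\mu(E).\qquad\square
$$

**Proof of Corollary 3.1.** Let $V=\{(x,y):\ell_x(y)>v(y)\}$. By Theorem 3.1(i), $\pi$-almost every pair with $a(x)>0$ or $b(y)>0$ lies in $V$. By part (ii), each of the two measures to be bounded is therefore at most $\pi(V)$.

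For $(x,y)\in V$, put $z_t=(1-t)x+ty$. Taylor's formula gives
$$
0>v(y)-\ell_x(y)\ge|y-x|^2\int_0^1(1-t)\{\kappa-\lambda(z_t)\}\,dt,
$$
so $\kappa<\int_0^12(1-t)\lambda(z_t)\,dt$. Each $\pi_t$ is carried by $C$. Integrating over $V$ and applying Theorem 3.2, we obtain
$$
\kappa\,\pi(V)\le\int_0^12(1-t)\int\lambda\,d\pi_t\,dt\le\int_C\lambda\,d\mu.\qquad\square
$$

**Proof of Theorem 3.3.** Write $\Lambda=\int\lambda\,d\mu$ and
$$
\Gamma=\{x\in K:\lambda(x)\le\kappa/2\}.
$$
This set is compact, $\nabla^2v$ is positive definite on it, and $\mu(K\setminus\Gamma)\le2\Lambda/\kappa$.

Bisect $[-1,1]^d$ repeatedly, cycling through the coordinates, to obtain a binary tree of closed boxes of depth $dm$. The leaves have diameter $2^{1-m}\sqrt d\le\kappa/(2L)$. If a leaf $C$ meets $\Gamma$, then $\lambda\le\kappa$ on $C$, so $v$ is convex there. Hence $S_C=\Gamma\cap C$ is supporting for every leaf.

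Now let $C$ be a box whose two halves have been assigned supporting sets $S',S''\subset\Gamma$. Apply Theorem 3.1 to $(S',C)$ and to $(S'',C)$, obtaining residuals $a',b'$ and $a'',b''$. For an empty set, take the residuals to be zero. Define
$$
S_C=\bigl(\{x\in S':a'(x)=0\}\cup\{x\in S'':a''(x)=0\}\bigr)\cap\{b'=b''=0\}.
$$
This is a compact subset of $\Gamma\cap C$, and it is supporting by (3.1). Corollary 3.1 gives
$$
\mu\bigl((S'\cup S'')\setminus S_C\bigr)\le\frac4\kappa\int_C\lambda\,d\mu.
$$
Boxes at the same level overlap only in null sets, so each of the $dm$ levels loses mass at most $4\Lambda/\kappa$. The set assigned to the root has the required properties. $\square$

**Proof of Theorem 4.1.** Put $\varphi(x)=EF(x+\eta Z_0)$. The kernel $k$ is $C^3$, and its partial derivatives of order at most three have $L_1$ norms bounded by an absolute constant. The $i$th derivative of $\varphi$ therefore has Hilbert–Schmidt norm $O(d^{i/2}\eta^{-i})$ for $i\le3$. With $M_0$ large,
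$$
|\nabla\varphi|\le M^5,\qquad\|\nabla^2\varphi\|\le M^{10},\qquad\|\nabla^3\varphi\|\le M^{15}. \tag{A.2}
$$
Given $X$, the matrix $\hat H$ is unbiased for $H=\nabla^2\varphi(X)$. Each integral $\int(\partial_i\partial_l k)^2/k$ is bounded by an absolute constant, so $E(\|\hat H-H\|^2\mid X)=O(d^2\eta^{-4}/n)$. Markov's inequality gives
$$
P(\|\hat H-H\|>M^{-12}/4\mid X)\le M^{-93}. \tag{A.3}
$$

(i) All evaluation points lie in $K+M^{-1}B$. We have
$$
|F(W)-F(X)|\le M\eta\sqrt d+2M^{-70}\le M^{-2},
$$
and the second difference in (T2) is at least $-4M^{-70}$. So neither (T1) nor (T2) can occur.

For the nonadaptive form, write $F$ as a convex function plus an error bounded by $M^{-70}$. Smoothing the two terms separately gives $\lambda_{\min}(H)\ge-M^{-60}$. A round can therefore reject only on the event in (A.3), and the total probability of rejection is at most $1/M$.

(ii) Let $p_1$ be the probability that a round meets (T1), and put $p_2=\mu\{x\in K:\lambda(x)>M^{-12}\}$. We claim that $p_1>M^{-2}$ or $p_2>M^{-22}$. If neither holds, then by (A.2),
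$$
\int_K|F-\varphi|\,d\mu\le2M^{-2},\qquad\int_K\lambda\,d\mu\le2M^{-12}.
$$
Apply Theorem 3.3 to $\mu|_K$, with $\kappa=M^{-2}$ and $L=M^{15}$. Since $2+4dm\le M^2$, we obtain a supporting set $S\subset K$ with $\mu(K\setminus S)\le2M^{-8}$.

If $S$ is empty, then $g=0$ contradicts the hypothesis. Otherwise, $g_S$ and $v$ agree on $S$ and are $2M^5$-Lipschitz on $B$. They differ by at most $8M^5$ on $K$, and so
$$
\int_K|F-g_S|\,d\mu\le2M^{-2}+\kappa/2+16M^{-3}\le1/M.
$$
This again contradicts the hypothesis, and the claim follows.

Consider a round with $X\in K$, $\lambda(X)>M^{-12}$ and $\|\hat H-H\|\le M^{-12}/4$. Then $\lambda_{\min}(\hat H)<-3M^{-12}/4$, so the nonadaptive form rejects. Also $\theta^\top H\theta\le-M^{-12}/2$. Let $\Delta$ be the second difference in (T2). Since $Z_0$ is independent of $(X,\hat H)$,
$$
\begin{aligned}
E(\Delta\mid X,\hat H)&=\varphi(X+h\theta)+\varphi(X-h\theta)-2\varphi(X)\\
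&\le-M^{-12}h^2/2+M^{15}h^3/3\le-M^{-68}/4.
\end{aligned}
$$
As $\Delta\ge-2$, condition (T2) holds with conditional probability at least
$$
(M^{-68}/4-M^{-69})/2\ge M^{-69}.
$$
By the claim and (A.3), a round of either form rejects with probability at least $M^{-91}/2$. The probability of acceptance is thus at most $e^{-M/2}\le1/M$. $\square$

**Proof of Corollary 4.1.** Rescale the cube to $K=[-w,w]^d$, where $w=d^{-1/2}$, and let $\mu$ be uniform on $K$. Put $s=\varepsilon/(8d)$ and $M=\max\{M_0,\lceil2/(ws)\rceil\}$. Define $F_1(x)=F((1-s)x)$ on $(1-s)^{-1}K$, and $F_1=0$ elsewhere. Reject if $F_1>F+s$ at any of $M$ points drawn from $\mu$. Otherwise apply the test of Section 4.1 to $F_1$.

If $F$ is convex, then $F_1\le(1-s)F+sF(0)\le F+s$ on $K$. Moreover, $F_1$ is convex with values in $[0,1]$ on $K+wsB$, hence $M$-Lipschitz on $K+M^{-1}B$. The test accepts.

Now suppose that $F$ is at distance at least $\varepsilon$ from every convex function. If $\mu\{F_1>F+s\}>\varepsilon/8$, the first step rejects with probability at least $1-e^{-2}$. Otherwise, a change of variables gives $\int(F-F_1)\,d\mu\le ds$, and so
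$$
\int|F-F_1|\,d\mu=2\int(F_1-F)_+\,d\mu+\int(F-F_1)\,d\mu\le2(s+\varepsilon/8)+ds\le5\varepsilon/8.
$$
Thus $F_1$ is at distance at least $3\varepsilon/8>1/M$ from $\mathcal K$, and Theorem 4.1(ii) applies. $\square$

**Proof of Proposition 4.1.** (i) Let $\bar r(u)=\sup\{s\le1:su\in A\}$. By convexity, $\bar r(u)$ stays in the bisection interval, so
$$
r_0\le r(u)\le\bar r(u)\le r(u)+2^{-j}\le(1+\tau)r(u).
$$
It follows that $D$ is empty. The gauge $\bar G(x)=|x|/\bar r(x/|x|)$ of $A\cap B$ is convex and $r_0^{-1}$-Lipschitz. On $2B$,
$$
|F-r_0\bar G/2|\le2^{-j}/r_0\le M^{-70}.
$$
Theorem 4.1(i) applies.

(ii) For a Borel set $E$ and $0<s<1$, log-concavity and (4.1) give
$$
\mu((1-s)E)\ge(1-s)^d\int_Ef(x)^{1-s}f(0)^s\,dx\ge(1-s)^de^{-sT^3}\mu(E)\ge\mu(E)-2sT^3.
$$
Take $E=\{G\le1+\tau\}$ and $s=2\tau$. By homogeneity, $(1-s)E\subset\{G<1-\tau\}$. Therefore
$$
\mu\{|G-1|\le\tau\}\le4/T\le\varepsilon/8. \tag{A.4}
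$$

If $\mu(D)>\varepsilon/8$, step (S1) is passed with probability at most $e^{-\varepsilon T^2/8}\le1/M$. Assume then that $\mu(D)\le\varepsilon/8$. By Theorem 4.1(ii), it suffices to rule out a function $g\in\mathcal K$ with $\int_B|F-g|\,d\mu\le1/M$. For such a function, Markov's inequality gives
$$
\mu\{x\in B:|G(x)-2g(x)/r_0|>\tau\}\le\frac2{r_0\tau M}=\frac2T\le\varepsilon/8. \tag{A.5}
$$
Consider the convex set $K_0=\{x\in B:g(x)\le r_0/2\}$. Let $x\in B$ lie outside $D$ and outside the sets in (A.4) and (A.5). Either $G(x)<1-\tau$, and $x$ belongs to both $A$ and $K_0$; or $G(x)>1+\tau$, and it belongs to neither. With (4.1), this gives $\mu(A\triangle K_0)\le\varepsilon/2$, a contradiction. $\square$

**Proof of Theorem 2.1.** Draw and query $N=T^2$ points. Accept if those lying in $A$ do not affinely span $\mathbb R^d$. Otherwise choose $d+1$ of them, spanning a simplex in which all sample points in $A$ have barycentric coordinates in $[-2,2]$. By Cramer's rule, a simplex of maximal volume has this property.

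Choose affine coordinates in which the simplex is regular, centered at the origin, and of circumradius $1/(2d+2)$. Its inradius is $1/(2d(d+1))\ge r_0$. The region $\Pi$ of points with barycentric coordinates in $[-2,2]$ is contained in $B$. Run the radial test in these coordinates, with fresh draws.

A convex set $A$ contains the simplex, and is accepted by Proposition 4.1(i). Suppose instead that $A$ is $\varepsilon$-far from convex; in particular, $\mu(A)\ge\varepsilon$. For large $c_0$, each of the following events has probability at most $1/20$.

1. *No simplex is found.* The sample is almost surely in general position. The number of its points in $A$ is binomial with mean at least $c_0dT$, so Chebyshev's inequality applies.

2. *The chosen region has $\mu(A\setminus\Pi)>\varepsilon/8$.* We use the compression argument of Littlestone and Warmuth (1986). The region is determined by $d+1$ sample points, and none of the others falls in $A\setminus\Pi$. A union bound over these points gives probability at most
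$$
N^{d+1}(1-\varepsilon/8)^{N-d-1}\le\exp(4dT-c_0dT/16).
$$

3. *Some sample point has density below $e^{-T^3}\sup f$.* By (F3) and Markov's inequality, the probability is at most $Nd/T^3\le1/c_0$.

Outside these events (4.1) holds, because a log-concave density is at least as large at the centroid of a simplex as its minimum over the vertices. By Proposition 4.1(ii), the test rejects with probability at least $(17/20)(1-1/M)>2/3$. The queries are counted in Appendix B. $\square$

**Proof of Theorem 2.2.** Draw and query Gaussian points $X_1,\dots,X_T$. For each $i$, run the nonadaptive radial test in the coordinates $x\mapsto(x-X_i)/T$. Accept if no $X_i$ lies in $A$, or if at least one run accepts.

Suppose that $A$ is convex. Its inner parallel sets are convex, so (F4) and the coarea formula give
$$
\mu\{x\in A:\operatorname{dist}(x,A^c)\le T^{-2}\}\le4d^{1/4}T^{-2}.
$$
Except with probability $4d^{1/4}/T$, every $X_i\in A$ thus yields coordinates in which $r_0B\subset A$. By Proposition 4.1(i), the probability of rejection is at most $4d^{1/4}/T+1/M<1/3$.

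Suppose that $A$ is $\varepsilon$-far from convex. No $X_i$ lies in $A$ with probability at most $e^{-\varepsilon T}$. Some $|X_i|$ exceeds $T/2$ with probability at most $4d/T$. If $|X_i|\le T/2$, the ball of radius $T$ about $X_i$ omits mass at most $4d/T^2\le\varepsilon/8$, and $f(X_i)\ge e^{-T^2/8}\sup f$. Hence (4.1) holds for the $i$th run. By Proposition 4.1(ii), the probability of acceptance is at most $e^{-\varepsilon T}+4d/T+T/M<1/3$. $\square$

## Appendix B: Computational details

The test of Section 4.1 makes $M^{92}$ draws from $\mu$ and at most $M^{92}(n+4)\le M^{229}$ evaluations. In the radial test, $M=T^8$. An evaluation of $G$ costs $j=O(\log T)$ membership queries, or at most $2^j\le2T^{563}$ when they are made in advance. Step (S1) and the preliminary sample involve at most $2T^2$ further points, and Theorem 2.2 repeats the radial test $T$ times. All counts are thus bounded by a fixed power of $T$, and hence by $(2d/\varepsilon)^c$ for an absolute constant $c$.

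The simplex in Theorem 2.1 need not be found by maximizing volume. It suffices to apply the approximate barycentric spanner algorithm of Awerbuch and Kleinberg (2008) to the vectors $(1,X_i)$, $X_i\in A$, which takes polynomially many arithmetic operations. The remaining work consists of sampling, averaging and symmetric eigenvalue problems of order $d$.

## References

Ambrosio, L., Gigli, N. and Savaré, G. (2008). *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser, Basel.

Awerbuch, B. and Kleinberg, R. (2008). Online linear optimization and adaptive routing. *J. Comput. System Sci.* **74** 97–114.

Ball, K. (1993). The reverse isoperimetric problem for Gaussian measure. *Discrete Comput. Geom.* **10** 411–420.

Barber, R. F. and Samworth, R. J. (2021). Local continuity of log-concave projection, with applications to estimation under model misspecification. *Bernoulli* **27** 2437–2472.

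Berman, P., Raskhodnikova, S. and Yaroslavtsev, G. (2014). $L_p$-testing. In *Proc. STOC*.

Blais, E. and Bommireddi, A. (2020). On testing and robust characterizations of convexity. In *Proc. APPROX/RANDOM*.

Bobkov, S. and Madiman, M. (2011). The entropy per coordinate of a random vector is highly constrained under convexity conditions. *IEEE Trans. Inform. Theory* **57** 4940–4954.

Borell, C. (1975). Convex set functions in $d$-space. *Period. Math. Hungar.* **6** 111–136.

Caffarelli, L. A. and McCann, R. J. (2010). Free boundaries in optimal transport and Monge–Ampère obstacle problems. *Ann. of Math.* **171** 673–730.

Chen, X., De, A., Nadimpalli, S., Servedio, R. A. and Waingarten, E. (2025). Lower bounds for convexity testing. In *Proc. SODA*.

Chen, X., Freilich, A., Servedio, R. A. and Sun, T. (2017). Sample-based high-dimensional convexity testing. In *Proc. APPROX/RANDOM*.

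Dümbgen, L., Samworth, R. and Schuhmacher, D. (2011). Approximation by log-concave distributions, with applications to regression. *Ann. Statist.* **39** 702–730.

Ferreira Pinto, R., Jr. (2024). Directed isoperimetry and monotonicity testing: A dynamical approach. In *Proc. FOCS*.

Fischer, E., Lehman, E., Newman, I., Raskhodnikova, S., Rubinfeld, R. and Samorodnitsky, A. (2002). Monotonicity testing over general poset domains. In *Proc. STOC*.

Harms, N. and Yoshida, Y. (2022). Downsampling for testing and learning in product distributions. In *Proc. ICALP*.

Klivans, A., O'Donnell, R. and Servedio, R. A. (2008). Learning geometric concepts via Gaussian surface area. In *Proc. FOCS*.

Koenker, R. and Mizera, I. (2010). Quasi-concave density estimation. *Ann. Statist.* **38** 2998–3027.

Kur, G., Dagan, Y. and Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.

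Lee, Y. T., Sidford, A. and Vempala, S. (2018). Efficient convex optimization with membership oracles. In *Proc. COLT*.

Littlestone, N. and Warmuth, M. (1986). Relating data compression and learnability. Technical report, Univ. California, Santa Cruz.

McCann, R. J. (1997). A convexity principle for interacting gases. *Adv. Math.* **128** 153–179.

Rademacher, L. and Vempala, S. (2004). Testing geometric convexity. In *Proc. FSTTCS*.

Santambrogio, F. (2015). *Optimal Transport for Applied Mathematicians*. Birkhäuser, Cham.
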